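\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{palatino,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=black]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\He}{\mathbb{H}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calJ}{\mathcal{J}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

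\title{Big pieces of intrinsic bilipschitz graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A Rickman rug is a bilipschitz image of the parabolic plane $\W$ in the first Heisenberg group $\He$. Orponen proved that Rickman rugs have corona decompositions by intrinsic bilipschitz graphs, and asked if they have big pieces of such graphs. We show that they do. More generally, a $3$-regular set has big pieces of intrinsic bilipschitz graphs if and only if it has big vertical projections and big pieces of Lipschitz images of subsets of $\W$.

There are two applications. First, odd singular integrals and the Heisenberg Riesz transform are $L^{2}$-bounded on Rickman rugs. Second, there is an $\He$-regular surface which meets every Lipschitz image of a subset of $\W$ in a null set. So, rectifiability in the sense of Pauls differs from rectifiability in the sense of Franchi, Serapioni, and Serra Cassano.
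\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is about Lipschitz maps from the parabolic plane $\W$, or from its subsets, to the first Heisenberg group $\He$. I will show that their images are made of large pieces of \emph{intrinsic bilipschitz graphs}, and that general intrinsic Lipschitz graphs are not. Some background comes first; the definitions are collected in Section \ref{s:defs}.

In $\R^{n}$, the theory of David and Semmes \cite{DS1,DS2} rests on the equivalence of several conditions on an Ahlfors regular set. Among them are big pieces of Lipschitz images, big pieces of sets with big pieces of Lipschitz graphs \cite{AS}, the $L^{2}$-boundedness of singular integral operators (SIOs) with odd kernels, and a Carleson estimate for the squares of $\beta$-numbers. To get big pieces of Lipschitz graphs, one adds a hypothesis on projections \cite{DS3}. For Lipschitz images in parabolic spaces, see the recent work \cite{BHS}.

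For surfaces in $\He$, graphs and images have led to two separate theories. One is based on the \emph{$\He$-regular surfaces} and \emph{intrinsic Lipschitz graphs} (iLGs) of Franchi, Serapioni, and Serra Cassano \cite{FSS1,FSS2}. The other, proposed by Pauls \cite{Pa}, is based on Lipschitz images of subsets of $\W$. The iLGs have turned out to be too rough for harmonic analysis. Building on \cite{NY}, Chousionis, Li, and Young \cite{CLY1,CLY2} showed that the Riesz transform can be unbounded on an iLG, and that the best exponent in the Carleson estimate for $\beta$-numbers is $4$ instead of $2$. Less is known about Lipschitz images. One reason is that Lipschitz maps on $\W$ need not be differentiable anywhere.

\subsection{Rickman rugs and Lipschitz images}
Following Orponen \cite{Or}, a \emph{Rickman rug} is the image of a bilipschitz map $\W \to \He$, and an \emph{intrinsic bilipschitz graph} is a set which is both an iLG and a Rickman rug. The main theorem of \cite{Or} gives every Rickman rug a corona decomposition by intrinsic bilipschitz graphs. Whether the stronger big pieces property holds is \cite[Question 1]{Or}. The answer is positive.

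\begin{thm}\label{main}
Rickman rugs have big pieces of intrinsic bilipschitz graphs, with constants depending only on the bilipschitz constant of the rug.
\end{thm}

The only result needed from \cite{Or} is that Rickman rugs have big vertical projections. The rest follows from the next theorem, where the map need not be bilipschitz, or defined on the whole plane. Here $\Pi$ is the vertical projection to $\W$.

\begin{thm}\label{decomposition}
For every $\epsilon > 0$ there is $N \in \N$ with the following property. If $E \subset [0,1)^{2} \subset \W$ and $f \colon E \to \He$ is $1$-Lipschitz, then $E = Z \cup E_{1} \cup \ldots \cup E_{N}$, where $|\Pi(f(Z))| \leq \epsilon$, each restriction $f|_{E_{j}}$ is $N$-bilipschitz, and each $f(E_{j})$ is contained in an intrinsic $N$-bilipschitz graph over $\W$.
\end{thm}

This generality leads to necessary and sufficient conditions. A set is \emph{Pauls rectifiable} if it can be covered, up to an $\calH^{3}$ null set, by countably many Lipschitz images of subsets of $\W$. The quantitative version of this property is abbreviated BPLI, and "big pieces of intrinsic bilipschitz graphs" is abbreviated BPiBG.

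\begin{thm}\label{characterisation}
\leavevmode
\begin{itemize}
\item[(a)] A subset of $\He$ is Pauls rectifiable if and only if it can be covered, up to an $\calH^{3}$ null set, by countably many intrinsic bilipschitz graphs.
\item[(b)] A $3$-regular set has BPLI if and only if it has big pieces of $3$-regular sets with BPiBG.
\item[(c)] A $3$-regular set has BPiBG if and only if it has BPLI and big vertical projections.
\end{itemize}
\end{thm}

\subsection{Singular integrals and Pauls rectifiability}
The motivation in \cite{Or} was to find surfaces which could replace iLGs in harmonic analysis. The next result shows that intrinsic bilipschitz graphs do this job.

\begin{thm}\label{sio}
Let $S \subset \He$ be a $3$-regular set with BPLI, for instance a Rickman rug. Then all SIOs with admissible kernels, including the Riesz transform, are bounded on $L^{2}(S)$, and $S$ satisfies the geometric lemma with exponent $2$.
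\end{thm}

Earlier boundedness results concern $C^{1,\alpha}$ graphs \cite{CFO}, graphs satisfying a vertical Dini condition \cite{FO1}, and Lipschitz flags \cite{FO2}. Chousionis, Li, and Young \cite{CLY1} asked for natural classes of surfaces which satisfy the geometric lemma with exponent $2$, and Theorem \ref{sio} provides one.

Two questions remain. Is every iLG, or every $\He$-regular surface, Pauls rectifiable? And does Theorem \ref{sio} have a converse for such surfaces? The first question is stated as an open problem in \cite{DFO,Or}. Positive answers under extra regularity are due to Cole and Pauls \cite{CP}, Bigolin and Vittone \cite{BV}, and Di Donato, F\"assler, and Orponen \cite{DFO}. In a different Carnot group, a counterexample was found by Antonelli and Le Donne \cite{AL}. Related to the second question, Hoffman and Jaye \cite{HJ} have constructed regular product measures which are not uniformly rectifiable, although SIOs are bounded on them. One example gives a negative answer to both questions.

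\begin{thm}\label{example}
There is an iLG $\Gamma \subset \He$, which is also an $\He$-regular surface, such that
\[ \calH^{3}(\Gamma \cap f(E)) = 0 \]
for every $E \subset \W$ and every Lipschitz map $f \colon E \to \He$. Nevertheless, both conclusions of Theorem \ref{sio} hold for $\Gamma$.
\end{thm}

The proofs are specific to the first Heisenberg group, and they do not settle the following.

\begin{question}
For $n \geq 2$, is every iLG of codimension $1$ in $\He^{n}$ covered, up to a null set, by countably many Lipschitz images of subsets of $\He^{n-1} \times \R$?
\end{question}

\subsection{Definitions and notation}\label{s:defs}
The group $\He$ is $\R^{3}$ with the product
\[ (x,y,t) \cdot (x',y',t') = (x+x',y+y',t+t'+\tfrac{1}{2}(xy'-x'y)) \]
and the metric $d(p,q) = \|p^{-1} \cdot q\|$, where $\|(x,y,t)\| = \max\{\sqrt{x^{2}+y^{2}},\sqrt{|t|}\}$. The dilations are $\delta_{r}(x,y,t) = (rx,ry,r^{2}t)$. We identify the subgroup $\W = \{x = 0\}$ with $\R^{2}$, so that $\|(y,t)\| = \max\{|y|,\sqrt{|t|}\}$. Balls are closed. A \emph{rotation} is a rotation around the $t$-axis, and a \emph{vertical plane} is a left translate of a rotated copy of $\W$. We write $|\cdot|$ for outer Lebesgue measure on $\W$, which is a multiple of $\calH^{3}|_{\W}$, and $\calH^{3}_{\infty}$ for Hausdorff content.

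Let $\Pi(x,y,t) = (y,t+\tfrac{1}{2}xy)$. A set $\Gamma$ is an \emph{intrinsic $L$-Lipschitz graph over $\W$} if $\Pi \colon \Gamma \to \W$ is a bijection and $|x'-x| \leq L\|\Pi(p^{-1} \cdot p')\|$ for all $p,p' \in \Gamma$, where $x,x'$ are the first coordinates of $p,p'$. An iLG is a rotation of such a set. It is an \emph{intrinsic $L$-bilipschitz graph} if it is also the image of an $L$-bilipschitz map $\W \to \He$. An \emph{$\He$-regular surface} is locally the zero set of a continuous function whose horizontal gradient is continuous and non-vanishing.

A closed set $S \neq \emptyset$ is \emph{$3$-regular} if $\calH^{3}(S \cap B(p,r)) \sim r^{3}$ for all $p \in S$ and $r > 0$. (Bounded regular sets can be included by adding a vertical plane.) In the next three definitions, there should be constants $c,L$ which work for all balls $B = B(p,r)$ centred on $S$.
\begin{itemize}
\item $S$ has \emph{big pieces} of a family $\mathcal{E}$ if $\calH^{3}(S \cap B \cap S') \geq cr^{3}$ for some $S' \in \mathcal{E}$. The constants describing the members of $\mathcal{E}$ are always assumed to be uniform.
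\item $S$ has \emph{BPLI} if $\calH^{3}(S \cap B \cap f(E)) \geq cr^{3}$ for some $E \subset \W$ with $\diam E \leq r$ and some $L$-Lipschitz map $f \colon E \to \He$.
\item $S$ has \emph{big vertical projections} (BVP) if $|\Pi(\mathcal{R}(S \cap B))| \geq cr^{3}$ for some rotation $\mathcal{R}$.
\end{itemize}

A kernel $K \in C^{\infty}(\He \setminus \{0\})$ is \emph{admissible} if $|\partial_{x}^{i}\partial_{y}^{j}\partial_{t}^{k}K(p)| \lesssim_{i,j,k} \|p\|^{-3-i-j-2k}$, and either $K(-x,-y,-t) \equiv -K(x,y,t)$ or $K(-x,-y,t) \equiv -K(x,y,t)$. The Riesz kernel, that is, the horizontal gradient of the fundamental solution of the sub-Laplacian, has components of the second type. The SIO with kernel $K$ is \emph{bounded on $L^{2}(S)$} if the operators
\[ \varphi \mapsto \int_{S \setminus B(p,\epsilon)} K(q^{-1} \cdot p)\varphi(q) \, d\calH^{3}(q), \qquad \epsilon > 0, \]
are uniformly bounded on $L^{2}(\calH^{3}|_{S})$. Finally, let
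\[ \beta(p,r)^{2} := \inf_{\V} \, r^{-5}\int_{S \cap B(p,r)} \dist(q,\V)^{2} \, d\calH^{3}(q), \]
where $\V$ ranges over vertical planes. The \emph{geometric lemma with exponent $2$} is the estimate $\int_{0}^{R}\int_{S \cap B(p_{0},R)} \beta(p,r)^{2} \, d\calH^{3}(p) \, \frac{dr}{r} \lesssim R^{3}$ for $p_{0} \in S$ and $R > 0$.

\subsection{Outline of the paper}
As in \cite{Or}, intrinsic bilipschitz graphs are described by a function $\tau(y,t)$ with $|\partial_{y}^{2}\tau| \lesssim 1$ and $\partial_{t}\tau \sim 1$. Section \ref{s:prelim} contains an extension lemma for such functions. It takes the place of the inductive construction in \cite{Or}, and it works on arbitrary sets.

The lemma is used twice. In Section \ref{s:lipschitz}, we make the second component of $f$ into a new variable, and extend $f$ by a function $\tau$ for which $\partial_{t}\tau$ is merely bounded. In Section \ref{s:flipping}, we make $\partial_{t}\tau$ positive by reflecting dyadic rectangles, and extend again. This proves Theorems \ref{main}, \ref{decomposition}, and \ref{characterisation}(a). The rest of Theorem \ref{characterisation} is proved in Section \ref{s:regular}, and Theorems \ref{sio} and \ref{example} in Sections \ref{s:sio} and \ref{s:example}.

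\section{Preliminaries}\label{s:prelim}

\subsection{Tame and monotone functions}
We use the coordinates $[x,y,u] := (x,y,u-\tfrac{1}{2}xy)$, so that $\Pi[x,y,u] = (y,u)$. For $p = [x,y,u]$ and $p' = [x',y',u']$, write
\[ h(p,p') := u'-u-x(y'-y). \]
Then $p^{-1} \cdot p' = [x'-x,y'-y,h(p,p')]$, and
\begin{equation}\label{metric} d(p,p') \sim |x'-x| + |y'-y| + |h(p,p')|^{1/2}. \end{equation}
Left translations therefore preserve the areas of $\Pi$-images, and $\Pi(B(p,r))$ lies in a parallelogram of area $\sim r^{3}$. Hence $|\Pi(V)| \lesssim \calH^{3}_{\infty}(V)$ for all $V \subset \He$. On an iLG $\Gamma$ over $\W$, the term $|x'-x|$ can be dropped from \eqref{metric}, so $\Pi(\Gamma \cap B(p,r))$ also contains such a parallelogram for $p \in \Gamma$. It follows that $\Gamma$ is $3$-regular, and
\begin{equation}\label{area} \calH^{3}(V) \sim |\Pi(V)|, \qquad V \subset \Gamma. \end{equation}

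\begin{definition}
Write $\dot{\tau} := \partial_{y}\tau$. A function $\tau \colon \W \to \R$ is \emph{$L$-tame} if $\tau$ is $C^{1}$ in $y$, $\dot{\tau}$ is $L$-Lipschitz in $y$, and $\tau$ is $L$-Lipschitz in $t$, all in the Euclidean sense. It is \emph{$L$-monotone} if in addition $\tau(y,t')-\tau(y,t) \geq (t'-t)/L$ for $t \leq t'$. We set
\[ \Psi_{\tau}(y,t) := [\dot{\tau}(y,t),y,\tau(y,t)] \quad \text{and} \quad \Gamma_{\tau} := \Psi_{\tau}(\W). \]
A \emph{model graph} is a rotation of $\Gamma_{\tau}$ for a monotone $\tau$.
\end{definition}

Both classes of sets $\Gamma_{\tau}$ are invariant under dilations and left translations, with the same constants. Vertical planes are model graphs. The next lemma is essentially in \cite{Or}.

\begin{lemma}\label{l:graph}
If $\tau$ is $L$-tame, then $\Psi_{\tau}$ is Lipschitz. If $\tau$ is $L$-monotone, then $\Psi_{\tau}$ is bilipschitz and $\Gamma_{\tau}$ is an iLG over $\W$. The constants depend only on $L$.
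\end{lemma}

\begin{proof}
Let $w = (y,t)$ and $w' = (y',t')$. By Taylor's formula, $v := \tau(\cdot,t')-\tau(\cdot,t)$ satisfies
\begin{equation}\label{landau} |\dot{v}(y)| \leq 2s^{-1}\sup_{[y,y+s]}|v| + Ls, \qquad s > 0. \end{equation}
Taking $s = |t'-t|^{1/2}$, we see that $\dot{\tau}$ is $4L$-Lipschitz on $\W$. Also,
\begin{equation}\label{defect} h(\Psi_{\tau}(w),\Psi_{\tau}(w')) = \tau(y',t')-\tau(y',t) + O(L|y'-y|^{2}). \end{equation}
So $\Psi_{\tau}$ is Lipschitz by \eqref{metric}. If $\tau$ is monotone, then $\Pi \circ \Psi_{\tau}$ is a bijection, and \eqref{defect} gives $d(w,w') \lesssim_{L} \|\Pi(\Psi_{\tau}(w)^{-1} \cdot \Psi_{\tau}(w'))\|$. This yields both remaining claims.
\end{proof}

\subsection{An extension lemma}
The convex envelope formula below is the one used by Azagra, Le Gruyer, and Mudarra \cite{ALM} for $C^{1,1}$ extensions. The point here is that it preserves one-sided bounds in the parameter $t$.

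\begin{lemma}\label{l:extension}
Let $\emptyset \neq F \subset \W$, and let $f \colon F \to \He$ be an $L$-Lipschitz map of the form $f(y,t) = [X(y,t),y,U(y,t)]$. Then $f = \Psi_{\tau}|_{F}$ for an $O_{L}(1)$-tame function $\tau$. If moreover
\begin{equation}\label{order} h(f(w),f(w')) \geq (t'-t)/L - L(y'-y)^{2} \end{equation}
for all $w = (y,t)$ and $w' = (y',t')$ in $F$ with $t \leq t'$, then $\tau$ can be taken $O_{L}(1)$-monotone.
\end{lemma}

\begin{proof}
For $w = (y,t) \in F$, let $P_{w}(z) := U(w) + X(w)(z-y)$, $z \in \R$. Then
\[ P_{w'}(z)-P_{w}(z) = h(f(w),f(w')) + (X(w')-X(w))(z-y'). \]
By \eqref{metric} and Young's inequality, there are $\alpha < \alpha'$ and $\Lambda > 0$, depending only on $L$, such that
\[ \alpha(t'-t) - \Lambda q(z) \leq P_{w'}(z)-P_{w}(z) \leq \alpha'(t'-t) + \Lambda q(z), \qquad t \leq t', \]
where $q(z) := (z-y)^{2}+(z-y')^{2}$. Under \eqref{order}, we may take $\alpha = 1/(2L)$. In terms of the subadditive function $\omega(s) := \max\{\alpha s,\alpha' s\}$, this reads
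\[ P_{w'}(z)-P_{w}(z) \leq \omega(t'-t) + \Lambda q(z), \qquad w,w' \in F. \]
Consequently, the functions
\begin{align*}
\tau_{-}(z,s) &:= \sup_{w' \in F} \, [P_{w'}(z) - \Lambda(z-y')^{2} - \omega(t'-s)], \\
\tau_{+}(z,s) &:= \inf_{w \in F} \, [P_{w}(z) + \Lambda(z-y)^{2} + \omega(s-t)]
\end{align*}
satisfy $\tau_{-} \leq \tau_{+}$, and are finite. For fixed $s$, let $\gamma_{s}$ be the convex envelope of $\varphi_{s}(z) := \tau_{+}(z,s) + \Lambda z^{2}$, and put $\tau(z,s) := \gamma_{s}(z) - \Lambda z^{2}$. Since $\tau_{-}(z,s) + \Lambda z^{2}$ is convex in $z$, we have $\tau_{-} \leq \tau \leq \tau_{+}$. In particular $|\tau(z,t)-P_{w}(z)| \leq \Lambda(z-y)^{2}$ for $w = (y,t) \in F$, so $\Psi_{\tau}(w) = f(w)$.

The function $\varphi_{s}(z) - 2\Lambda z^{2}$ is concave. So, if $z = \sum \lambda_{i}z_{i}$ is a convex combination, then
\[ \gamma_{s}(z+r)+\gamma_{s}(z-r) \leq \sum \lambda_{i}[\varphi_{s}(z_{i}+r)+\varphi_{s}(z_{i}-r)] \leq 2\sum \lambda_{i}\varphi_{s}(z_{i}) + 4\Lambda r^{2}. \]
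Taking the infimum, we get $0 \leq \gamma_{s}'' \leq 4\Lambda$, and hence $|\partial_{y}^{2}\tau| \leq 2\Lambda$. Finally, $\varphi_{s'} \leq \varphi_{s} + \omega(s'-s)$ for all $s,s' \in \R$, and convex envelopes inherit this inequality. It says that $\alpha \leq \partial_{t}\tau \leq \alpha'$.
\end{proof}

\subsection{Lemmas on dyadic rectangles}
Let $\calD$ be the family of rectangles $Q = I \times J$, where $I,J$ are half-open dyadic intervals with $|J| = |I|^{2}$. Write $\ell(Q) := |I|$ and $\lambda Q := B(c_{Q},\lambda\ell(Q))$, where $c_{Q}$ is the centre of $Q$. Each rectangle has eight children. Let $Q_{0} := [0,1)^{2}$, and let $g_{Q}$ be the mean of a function $g$ over $Q$. A family $\calB \subset \calD$ is \emph{$C$-Carleson} if $\sum_{Q \in \calB, Q \subset R}|Q| \leq C|R|$ for all $R \in \calD$.

Let $A \geq 16$ be a power of $2$. We call $Q \in \calD$ \emph{$A$-steady for $g$} if $|g_{R}-g_{Q}| \leq 1/A$ for all $R \in \calD$ which meet $3Q$ and satisfy $\ell(Q)/A \leq \ell(R) \leq \ell(Q)$.

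\begin{lemma}\label{l:steady}
If $|g| \leq L$, the rectangles which are not $A$-steady for $g$ form an $O_{A,L}(1)$-Carleson family.
\end{lemma}

\begin{proof}
By scaling, it suffices to sum over $Q \subset Q_{0}$, and we may assume that $g$ vanishes outside $10Q_{0}$. Up to translations and dilations, there are $O_{A}(1)$ possible pairs $(Q,R)$, so we fix their relative position. Then $g_{R+z}-g_{Q+z} = g \ast \psi_{\ell(Q)}(c_{Q}+z)$, where $\psi_{r} := r^{-3}\psi \circ \delta_{1/r}$, and $\psi$ is a fixed combination of two indicators of rectangles with $\int \psi = 0$. If $|g_{R}-g_{Q}| > 1/A$, then $|g \ast \psi_{\ell(Q)}| > 1/(2A)$ on a ball $cQ \subset Q$, where $c = c(A,L) > 0$. Since $|\hat{\psi}(\xi)| \lesssim_{A} \min\{\|\xi\|,\|\xi\|^{-1}\}$, Plancherel's theorem gives $\sum |Q| \lesssim \sum_{j}\|g \ast \psi_{2^{-j}}\|_{2}^{2} \lesssim \|g\|_{2}^{2} \lesssim 1$.
\end{proof}

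The next lemma is a probabilistic version of the coding argument of Jones \cite{Jo}.

\begin{lemma}\label{l:coding}
Let $\calB$ be a $C$-Carleson family of rectangles in $Q_{0}$, and let $\epsilon > 0$. Apart from a set of measure $\leq \epsilon$, the square $Q_{0}$ is covered by $O_{C,\epsilon}(1)$ sets $F$ such that
\begin{equation}\label{coding} Q \in \calB, \; w \in F \cap Q, \; w' \in F \cap 2Q \quad \Longrightarrow \quad w,w' \text{ lie in the same child of } Q. \end{equation}
\end{lemma}

\begin{proof}
Let each $Q \in \calB$ choose, uniformly and independently, one of nine options: one of its children, or "none". Let $F$ consist of those $w \in Q_{0}$ such that every $Q \in \calB$ with $w \in Q$ chose the child containing $w$, and every $Q \in \calB$ with $w \in 2Q \setminus Q$ chose "none". Then \eqref{coding} holds, and $w \in F$ with probability $9^{-n(w)}$, where $n := \sum_{Q \in \calB}\mathbf{1}_{2Q}$. Since $\int n \leq 32C$, we have $n \leq n_{0} := 64C/\epsilon$ outside a set of measure $\epsilon/2$. If we take $N$ independent copies of $F$, the part of $Q_{0} \cap \{n \leq n_{0}\}$ left uncovered has expected measure at most $(1-9^{-n_{0}})^{N}$. This is below $\epsilon/2$ for large $N$.
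\end{proof}

\section{From tame to monotone functions}\label{s:flipping}

If $\tau$ is tame, then $\Psi_{\tau}$ may collapse where $\partial_{t}\tau$ is small, and fold where $\partial_{t}\tau$ changes sign. We discard the collapsed part, and undo the folds by changing the variable $t$.

\begin{proposition}\label{p:flip}
Let $\tau$ be $L$-tame and $\epsilon > 0$. There is $N = N(L,\epsilon)$ such that $Q_{0} = Z \cup F_{1} \cup \ldots \cup F_{N}$, where $\calH^{3}_{\infty}(\Psi_{\tau}(Z)) \leq \epsilon$, each $\Psi_{\tau}|_{F_{j}}$ is $N$-bilipschitz, and $\Psi_{\tau}(F_{j}) \subset \Gamma_{\tau_{j}}$ for an $N$-monotone function $\tau_{j}$.
\end{proposition}

\begin{proof}
Implicit constants may depend on $L$. Let $\eta \in 2^{-\N}$ be small in terms of $L$ and $\epsilon$, let $A = 2^{a} := \eta^{-2}$, and let $g := \partial_{t}\tau$. "Steady" means $A$-steady for $g$. If $Q$ is steady, then
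\begin{equation}\label{vertical} \tau(y,t')-\tau(y,t) = g_{Q}(t'-t) + O(\ell(Q)^{2}/A), \qquad (y,t),(y,t') \in 2Q. \end{equation}
Indeed, let $\rho := \ell(Q)/A$. At the cost $O(\rho^{2})$, we may round $t,t'$ to multiples of $\rho^{2}$. The $y$-derivative of the left hand side is $O(\ell(Q))$. So, at the cost $O(\rho\ell(Q))$, we may average it over the dyadic interval $I \ni y$ of length $\rho$. The result is $t'-t$ times the mean of $g$ over $I \times [t,t']$, and this mean is within $1/A$ of $g_{Q}$.

\emph{The exceptional set.} Let $Q$ be steady with $|g_{Q}| \leq \eta$. Apply \eqref{vertical}, and \eqref{landau} with $s = \sqrt{\eta}\,\ell(Q)$, to find
\[ d(\Psi_{\tau}(y,t),\Psi_{\tau}(y,t')) \lesssim \sqrt{\eta}\,\ell(Q), \qquad (y,t),(y,t') \in Q. \]
Hence $\Psi_{\tau}(Q)$ is covered by $O(\eta^{-1/2})$ balls of radius $O(\sqrt{\eta}\,\ell(Q))$, and $\calH^{3}_{\infty}(\Psi_{\tau}(Q)) \lesssim \eta|Q|$. Let $Z_{1}$ be the union of all such $Q \subset Q_{0}$. Summing over the maximal ones gives $\calH^{3}_{\infty}(\Psi_{\tau}(Z_{1})) \lesssim \eta$.

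Next apply Lemma \ref{l:coding} to the non-steady rectangles in $Q_{0}$, with an exceptional set $Z_{2}$ of measure $\leq \eta$. Then $Z := Z_{1} \cup Z_{2}$ is as required. From now on, $F$ is one of the sets given by the lemma, with $Z_{1}$ removed.

\emph{The new variable.} Let $Q^{k}(w) \in \calD$ be the rectangle of side $2^{-k}$ containing $w \in Q_{0}$, and let $t_{k}(w)$ be the second coordinate of its centre. Let $\sigma(Q) \in \{-1,1\}$ be the sign of $g_{Q}$, chosen arbitrarily if $g_{Q} = 0$. Define
\[ H(w) := \sum_{k \geq 0} \sigma(Q^{k}(w))\,[t_{k+1}(w)-t_{k}(w)]. \]
Fix distinct points $w = (y,t)$ and $w' = (y',t')$ in $F$. Let $r := d(w,w') \in (2^{-n-1},2^{-n}]$ and $Q := Q^{n}(w)$. We claim that $Q$ is steady, and
\begin{equation}\label{height} H(w')-H(w) = \sigma(Q)(t'-t) + O(r^{2}/A^{2}). \end{equation}
Let $m \leq n$ be the largest index with $Q^{m}(w) = Q^{m}(w')$. If $m \leq k \leq n$, then $w' \in 2Q^{k}(w)$, but $w,w'$ do not lie in the same child of $Q^{k}(w)$. By \eqref{coding}, $Q^{k}(w)$ is steady. Since $w \notin Z_{1}$, we have $|g_{Q^{k}(w)}| > \eta > 1/A$. So, all the rectangles $Q^{i}(w),Q^{i}(w')$ with $k \leq i \leq k+a$ have the same sign. Varying $k$, we conclude that
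\[ \sigma(Q^{i}(w)) = \sigma(Q^{i}(w')) = \sigma(Q), \qquad m \leq i \leq n+a. \]
In the difference $H(w')-H(w)$, the terms with $k < m$ cancel. Those with $m \leq k \leq n+a$ telescope to $\sigma(Q)(t'-t) + O(4^{-n-a})$, and the rest sum to $O(4^{-n-a})$. This proves \eqref{height}.

Write $\Delta := H(w')-H(w)$. By \eqref{height}, $r^{2} \sim |y'-y|^{2} + |\Delta|$, so $\Phi(y,t) := (y,H(y,t))$ is bilipschitz on $F$. By \eqref{defect}, \eqref{vertical}, and \eqref{height},
\[ h(\Psi_{\tau}(w),\Psi_{\tau}(w')) = |g_{Q}|\Delta + O(|\Delta|/A + |y'-y|^{2}). \]
If $\Delta \geq 0$, this is at least $\eta\Delta/2 - O(|y'-y|^{2})$. Thus $\Psi_{\tau} \circ \Phi^{-1}$ satisfies \eqref{order} on $\Phi(F)$. Lemma \ref{l:extension} gives a monotone $\tau'$ with $\Psi_{\tau} = \Psi_{\tau'} \circ \Phi$ on $F$, and the proof is complete.
\end{proof}

\section{Decomposing Lipschitz maps}\label{s:lipschitz}

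Let $E \subset \W$, and let $f = [X,Y,U] \colon E \to \He$ be $1$-Lipschitz. Extend $X$ and $Y$ to $1$-Lipschitz functions on $\W$. Let $X_{Q},Y_{Q}$ be the means of the bounded functions $\partial_{y}X,\partial_{y}Y$ over $Q \in \calD$. We will change variables by the $1$-Lipschitz map
\[ G(y,t) := (Y(y,t),t). \]

Fix a small $\eta \in 2^{-\N}$, and let $A := \eta^{-5}$. A rectangle $Q \in \calD$ is \emph{good} if it is $A$-steady for $\partial_{y}X$ and $\partial_{y}Y$, and every dyadic $R \subset Q$ with $\ell(R) = \ell(Q)/A$ meets $E$. It is \emph{bad} if it meets $E$ and is not good.

The bad rectangles form an $O_{\eta}(1)$-Carleson family. The non-steady ones are handled by Lemma \ref{l:steady}. Every other bad $Q$ contains a maximal dyadic rectangle disjoint from $E$ with side at least $\ell(Q)/A$. These maximal rectangles are disjoint, and each arises from $O_{A}(1)$ choices of $Q$.

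\begin{lemma}\label{l:good}
Let $Q$ be good. The following hold with absolute implicit constants.
\begin{itemize}
\item[(i)] If $|Y_{Q}| \leq \eta^{4}$, then $|\Pi(f(E \cap Q))| \lesssim \eta|Q|$.
\item[(ii)] If $|X_{Q}|,|Y_{Q}| \leq \eta^{4}$, then $\calH^{3}_{\infty}(f(E \cap Q)) \lesssim \eta|Q|$.
\item[(iii)] If $|Y_{Q}| \geq \eta^{4}/2$, $w \in Q$, and $\ell(Q)/2 < d(w,w') \leq \ell(Q)$, then $d(G(w),G(w')) \geq \eta^{4}d(w,w')/8$.
\end{itemize}
\end{lemma}

\begin{proof}
After translations and dilations, $Q = Q_{0}$ and $0 \in f(E \cap Q)$. Thus $|X| \leq 1$ on $E \cap Q$. We have
\begin{equation}\label{horizontal} Y(y',t)-Y(y,t) = Y_{Q}(y'-y) + O(\eta^{5}), \qquad (y,t),(y',t) \in 2Q, \end{equation}
and similarly for $X$. To see this, round $y,y'$ to multiples of $1/A$, average over the dyadic interval of length $1/A^{2}$ containing $t$, and use steadiness.

In (iii), let $r := d(w,w')$. The claim is clear if $|t'-t|^{1/2} \geq \eta^{4}r/8$. Otherwise $|y'-y| = r$, and \eqref{horizontal} gives $|Y(w')-Y(w)| \geq \eta^{4}r/2 - \eta^{4}r/8 - O(\eta^{5}) \geq \eta^{4}r/8$.

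For (i), let $w = (y,t) \in E \cap Q$ and $m := \lfloor y/\eta^{2} \rfloor$. Choose $w = w_{0},w_{1},\ldots,w_{m} \in E \cap Q$ with $w_{i}$ within $\eta^{5}$ of $(y-i\eta^{2},t)$. By \eqref{horizontal}, $|Y(w_{i})-Y(w)| \lesssim \eta^{4}$. Therefore
\[ |U(w_{i+1})-U(w_{i})| \leq |h(f(w_{i}),f(w_{i+1}))| + |Y(w_{i+1})-Y(w_{i})| \lesssim \eta^{4}, \]
and $|U(w_{m})-U(w)| \lesssim \eta^{2}$. The point $w_{m}$ lies in one of the $\eta^{-2}$ dyadic rectangles $R$ of side $\eta$ which tile $[0,\eta) \times [0,1)$. For each such $R$ meeting $E$, fix $p_{R} \in f(E \cap R)$. If $w_{m} \in R$, our estimates show that
\[ |Y(w)-y(p_{R})| \lesssim \eta \quad \text{and} \quad |h(p_{R},f(w))| \lesssim \eta^{2}, \]
where $y(p_{R})$ is the second coordinate of $p_{R}$. So $\Pi(f(E \cap Q))$ is covered by $\eta^{-2}$ parallelograms of area $O(\eta^{3})$, which proves (i). In (ii), we also have $|X(w_{m})-X(w)| \lesssim \eta^{4}$. Then $f(E \cap Q)$ is covered by the balls $B(p_{R},O(\eta))$.
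\end{proof}

For $Q_{1} \in \calD$, let $E(Q_{1},\eta)$ be the set of those $w \in E \cap Q_{1}$ such that $|Y_{Q}| > \eta^{4}$ for all good $Q$ with $w \in Q \subset Q_{1}$.

\begin{lemma}\label{l:straight}
Let $\epsilon > 0$. Apart from a set of measure $\leq \epsilon|Q_{1}|$, the set $E(Q_{1},\eta)$ is a union of $O_{\eta,\epsilon}(1)$ sets $F$ on which $G$ is $O_{\eta}(1)$-bilipschitz, and $f = \Psi_{\tau} \circ G$ for an $O_{\eta}(1)$-tame function $\tau = \tau_{F}$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{l:coding} to the bad rectangles in $Q_{1}$, and let $F$ be one of the resulting sets, intersected with $E(Q_{1},\eta)$. For distinct $w,w' \in F$, the rectangle $Q \ni w$ with $\ell(Q)/2 < d(w,w') \leq \ell(Q)$ is good by \eqref{coding}. So $G|_{F}$ is bilipschitz by Lemma \ref{l:good}(iii). Now Lemma \ref{l:extension} applies to $f \circ (G|_{F})^{-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{decomposition}]
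The set $E \setminus E(Q_{0},\eta)$ is covered by disjoint good rectangles $Q \subset Q_{0}$ with $|Y_{Q}| \leq \eta^{4}$. By Lemma \ref{l:good}(i), its $(\Pi \circ f)$-image has measure $O(\eta)$. The same holds for the exceptional set in Lemma \ref{l:straight}, if we take it to have measure $\leq \eta$. Fix $\eta$ so that these contribute at most $\epsilon/2$. Each of the remaining $O_{\eta}(1)$ sets $G(F)$ lies in two unit dyadic squares. Apply Proposition \ref{p:flip} to $\tau_{F}$ on these squares, with errors summing to at most a small multiple of $\epsilon$, and pull the pieces back by $G$.
\end{proof}

Note that the graphs obtained are of the form $\Gamma_{\tau}$ with $\tau$ monotone. Rescaling the domain and the target, and pigeonholing, we get the following.

\begin{cor}\label{c:piece}
Let $E \subset \W$ with $\diam E \leq r$, and let $f \colon E \to \He$ be $L$-Lipschitz with $|\Pi(f(E))| \geq cr^{3}$. Then $\calH^{3}(f(E) \cap \Gamma_{\tau}) \gtrsim_{c,L} r^{3}$ for some $O_{c,L}(1)$-monotone $\tau$.
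\end{cor}

\begin{proof}[Proof of Theorem \ref{main}]
Let $f \colon \W \to \He$ be $M$-bilipschitz, $w \in \W$, and $r > 0$. The image of $E := B(w,r/M)$ lies in $B(f(w),r)$. By \cite[Section 5]{Or}, there is a rotation $\mathcal{R}$ such that $|\Pi(\mathcal{R}(f(E)))| \gtrsim_{M} r^{3}$. Apply Corollary \ref{c:piece} to $\mathcal{R} \circ f|_{E}$, and recall Lemma \ref{l:graph}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{characterisation}(a)]
The "if" part is trivial. For the converse, it suffices to cover $f(E)$, where $f$ is $1$-Lipschitz and $E \subset Q_{0}$. For almost every $w \in E$ and every small $\eta \in 2^{-\N}$, only finitely many bad rectangles in $Q_{0}$ contain $w$, and $(X_{Q},Y_{Q})$ converges as $Q \ni w$ shrinks.

The points where the limit is $(0,0)$ are covered, for each $\eta$, by disjoint rectangles as in Lemma \ref{l:good}(ii). So their image is $\calH^{3}$ null. The points where $\lim Y_{Q} \neq 0$ lie in the countably many sets $E(Q_{1},\eta)$. The images of these sets are covered, up to null sets, by countably many model graphs, by Lemma \ref{l:straight} and Proposition \ref{p:flip} with $\epsilon \to 0$. A rotation by $\pi/2$ treats the points where $\lim X_{Q} \neq 0$.
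\end{proof}

\section{Regular sets}\label{s:regular}

In this section $S$ is $3$-regular with BPLI, $\mu := \calH^{3}|_{S}$, and implicit constants may depend on the constants of $S$. In the definition of BPLI, we may assume that $E$ is compact and $f(E) \subset S \cap B$.

\subsection{Very big pieces}
The Euclidean model for the next lemma is in \cite{DS1,DS2}.

\begin{lemma}\label{l:vbp}
For every $\epsilon > 0$ there is $N$ such that each set $S \cap B(p,r)$ is covered, apart from $\mu$ measure $\epsilon r^{3}$, by $N$ sets $f(E)$, where $\diam E \leq r$ and $f$ is $N$-Lipschitz.
\end{lemma}

\begin{proof}
We use the dyadic cubes of David and Christ on $S$ \cite{Ch}. A cube $R$ of side $\ell(R)$ has diameter $\lesssim \ell(R)$ and contains a ball of $S$ of radius $\sim \ell(R)$. It suffices to cover a cube $R_{0}$ with $\ell(R_{0}) = 1$.

Suppose that $\emptyset \neq V = f_{1}(E_{1}) \cup \ldots \cup f_{N}(E_{N}) \subset R_{0}$, where the $E_{j}$ are compact, $\diam E_{j} \leq 1$, and the $f_{j}$ are $N$-Lipschitz. We will enlarge $V$ to a set of the same form, with $O(N^{4})$ in place of $N$, so that $\mu(R_{0} \setminus V)$ decreases by a fixed factor. Starting from a point and iterating then proves the lemma.

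The maximal cubes in $R_{0} \setminus V$ partition this set. Choose finitely many of them, $R_{1},R_{2},\ldots$, with sides $r_{1} \geq r_{2} \geq \ldots$ and at least half of the total measure. By maximality, there are $j(i)$ and $w_{i} \in E_{j(i)}$ with $\dist(f_{j(i)}(w_{i}),R_{i}) \lesssim r_{i}$. By BPLI, there are compact sets $A_{i} \subset B(0,r_{i}) \subset \W$ and $O(1)$-Lipschitz maps $g_{i} \colon A_{i} \to R_{i}$ with $\mu(g_{i}(A_{i})) \gtrsim \mu(R_{i})$.

Say that $k < i$ \emph{obstructs} $i$ if $j(k) = j(i)$ and $d(w_{k},w_{i}) \leq 4r_{k}$. The cubes $R_{i}$ obstructed by $k$ are disjoint and lie within $O(Nr_{k})$ of $R_{k}$, so their total measure is $O(N^{3})\mu(R_{k})$. By Chebyshev's inequality, the indices with $O(N^{3})$ obstructions carry half of $\sum \mu(R_{i})$. Colour these indices greedily with $O(N^{4})$ colours, so that indices of one colour have the same $j(i)$ and do not obstruct each other.

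For each colour, define $g(w_{i}+z) := g_{i}(z)$ for $z \in A_{i}$. If $k < i$ have this colour, $w \in w_{k}+A_{k}$, and $w' \in w_{i}+A_{i}$, then
\[ d(w,w') \geq \tfrac{1}{2}d(w_{k},w_{i}) \geq 2r_{k} \quad \text{and} \quad d(g(w),g(w')) \lesssim r_{k} + Nd(w_{k},w_{i}). \]
So $g$ is well defined and $O(N)$-Lipschitz, on a compact set of diameter $\leq 3$. Rescale the domains, and add the images of these maps to $V$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{characterisation}(c), and of "if" in (b)]
BPiBG clearly implies BPLI, and it implies BVP by \eqref{area}. Conversely, assume BPLI and BVP, and fix $B = B(p,r)$. After a rotation, $|\Pi(S \cap B)| \geq cr^{3}$. Apply Lemma \ref{l:vbp} with $\epsilon$ a small multiple of $c$. Since $|\Pi(\cdot)| \lesssim \calH^{3}(\cdot)$, one of the $N$ sets satisfies $|\Pi(f(E) \cap S \cap B)| \geq cr^{3}/(2N)$. Now apply Corollary \ref{c:piece} to the restriction of $f$ to $f^{-1}(S \cap B)$.

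If a set has big pieces of sets $S'$ with BPiBG, then Lemma \ref{l:vbp}, applied to $S'$, shows in the same way that it has BPLI.
\end{proof}

\subsection{Filling the holes}
The remaining part of Theorem \ref{characterisation} is contained in the next proposition.

\begin{proposition}\label{p:bp2}
$S$ has big pieces of $3$-regular sets which have big pieces of model graphs.
\end{proposition}

\begin{proof}
Fix a ball $B$ centred on $S$. After scaling, its radius is $\sim 1$, and there is a $1$-Lipschitz map $f \colon E \to S \cap B$ with $E \subset Q_{0}$ and $\mu(f(E)) \geq c \sim 1$. Passing to a Borel subset of $E$ with the same image, we may assume that $f$ is injective. Then $\nu(V) := \mu(f(E \cap V))$ is a Borel measure with $\nu(V) \lesssim |V|$. We use the notation of Section \ref{s:lipschitz}.

Call a dyadic rectangle $Q \subset Q_{0}$ \emph{heavy} if $\nu(Q') \geq c|Q'|/2$ whenever $Q \subset Q' \subset Q_{0}$. Let $F$ be the set of points of $E$ lying only in heavy rectangles. Then $\nu(F) \geq c/2$. For each heavy $Q$, fix $w_{Q} \in E \cap Q$. Since $f$ is injective and $S$ is regular,
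\begin{equation}\label{count} \#\{Q \text{ heavy} : \ell(Q) = r, \; f(w_{Q}) \in B(p,\Lambda r)\} \lesssim \Lambda^{3}, \qquad p \in \He, \; \Lambda \geq 1. \end{equation}
By Lemma \ref{l:good}(ii), we may fix $\eta \sim 1$ so small that $\max\{|X_{Q}|,|Y_{Q}|\} > \eta^{4}$ for all heavy good $Q$.

\emph{A stopping family.} Give each heavy rectangle a label, $X$ or $Y$. The label of $Q_{0}$ corresponds to the larger of $|X_{Q_{0}}|,|Y_{Q_{0}}|$. Suppose that the parent of $Q$ has label $Y$. If $|Y_{Q}| < \eta^{4}/2$ and $|X_{Q}| > \eta^{4}$, then $Q$ gets label $X$ and is called \emph{turning}; otherwise it keeps the label $Y$. The rule for label $X$ is symmetric. Thus, a heavy good rectangle with label $Y$ satisfies $|Y_{Q}| \geq \eta^{4}/2$. Between two consecutive turning rectangles, the bounded martingale $(X_{Q},Y_{Q})$ moves by at least $\eta^{4}/2$. By the orthogonality of martingale differences, the turning rectangles form a Carleson family.

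Let $\calB$ consist of the heavy rectangles which are bad, or turning, or have a non-heavy child. The children in the last case are disjoint, so $\calB$ is $O(1)$-Carleson.

\emph{The set $S'$.} Balls of $\He$ have volume $\sim r^{4}$, and $S$ is $3$-regular. So there is $c_{1} \in (0,1)$, $c_{1} \sim 1$, such that for each $Q \in \calB$ we can find $p_{Q} \in B(f(w_{Q}),\ell(Q))$ with $\dist(p_{Q},S) \geq 2c_{1}\ell(Q)$. Let
\[ D_{Q} := \{p_{Q} \cdot z : z \in \{x = 0\} \cup \{y = 0\}, \; \|z\| \leq c_{1}\ell(Q)\}. \]
Let $\V$ be a vertical plane through $f(w_{Q_{0}})$, and let $S'$ be the closure of $\V \cup f(F) \cup \bigcup_{Q \in \calB}D_{Q}$. The points added by the closure lie in $S$. Clearly $\calH^{3}(S' \cap S \cap B) \geq c/2$.

All points of $D_{Q}$ are at distance $\sim \ell(Q)$ from $S$. By \eqref{count}, a ball $B(p,r)$ therefore meets only $O(1)$ sets $D_{Q}$ with $\ell(Q) \geq 4r/c_{1}$. In particular, the sets $D_{Q}$ have bounded overlap. If $D_{Q}$ meets $B(p,r)$ and $\ell(Q) < 4r/c_{1}$, then by \eqref{count}, $Q$ lies in one of $O(1)$ heavy rectangles of side $\sim \min\{r,1\}$. The Carleson condition now gives $\calH^{3}(S' \cap B(p,r)) \lesssim r^{3}$.

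We claim that for every heavy $Q_{1}$ there is a model graph $\Gamma$, with constant $O(1)$, such that
\begin{equation}\label{claim} \calH^{3}(\Gamma \cap S' \cap B(f(w_{Q_{1}}),3\ell(Q_{1}))) \gtrsim |Q_{1}|. \end{equation}
This will finish the proof. Indeed, every ball centred on $S'$ contains, with comparable radius, either a ball of $\V$, or a ball of one of the two discs forming some $D_{Q}$, or a ball as in \eqref{claim}. So $S'$ is also lower regular, and has big pieces of model graphs.

\emph{Proof of \eqref{claim}.} If $Q_{1} \in \calB$, use $D_{Q_{1}}$. Otherwise assume, rotating by $\pi/2$ if necessary, that $Q_{1}$ has label $Y$. Let $\calL$ be the family of maximal members of $\calB$ in $Q_{1}$. Every $Q \subset Q_{1}$ which is not contained in a member of $\calL$ is heavy and good, with label $Y$. So Lemma \ref{l:good}(iii) applies to it. Let $F_{1} := (E \cap Q_{1}) \setminus \bigcup \calL \subset F$.

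Suppose first that $\nu(F_{1}) \geq c|Q_{1}|/4$. The map $G$ is bilipschitz on $F_{1}$, and we let $g := f \circ (G|_{F_{1}})^{-1}$.

In the opposite case, $\sum_{Q \in \calL}|Q| \gtrsim |Q_{1}|$. A greedy selection gives a finite family $\calL' \subset \calL$ with $\sum_{Q \in \calL'}|Q| \gtrsim |Q_{1}|$ and
\[ d(w_{Q},w_{Q'}) \geq 100\eta^{-4}\max\{\ell(Q),\ell(Q')\} \quad \text{for distinct } Q,Q' \in \calL'. \]
For such pairs, Lemma \ref{l:good}(iii), applied to an ancestor of $Q$, gives $d(G(w_{Q}),G(w_{Q'})) \geq \eta^{4}d(w_{Q},w_{Q'})/8$. Let $y_{Q}$ and $t_{Q}$ be the second coordinates of $p_{Q}$ and $w_{Q}$, and define
\[ g((y_{Q},t_{Q})+z) := p_{Q} \cdot z, \qquad Q \in \calL', \; z \in \W, \; \|z\| \leq c_{1}\ell(Q). \]
The ball of the domain belonging to $Q$ lies in $B(G(w_{Q}),2\ell(Q))$, and it is mapped isometrically into $B(f(w_{Q}),2\ell(Q))$. So the separation estimates show that $g$ is $O(1)$-Lipschitz.

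In both cases, $g$ is an $O(1)$-Lipschitz map with second component $y$, on a set of diameter $O(\ell(Q_{1}))$. Its image lies in $S' \cap B(f(w_{Q_{1}}),3\ell(Q_{1}))$ and has measure $\gtrsim |Q_{1}|$. By Lemma \ref{l:extension}, $g$ is a restriction of $\Psi_{\tau}$ for a tame $\tau$. Since $\calH^{3} \lesssim \calH^{3}_{\infty}$ on $S'$, Proposition \ref{p:flip}, rescaled and with small $\epsilon$, yields \eqref{claim}.
\end{proof}

\section{Singular integrals and $\beta$-numbers}\label{s:sio}

We use two known tools. The first is transference. If a $3$-regular set has big pieces of $3$-regular sets on which a given SIO is uniformly $L^{2}$-bounded, then the SIO is $L^{2}$-bounded on that set. This theorem of David \cite{Da} is proved for metric spaces in \cite[Theorem 6.3]{FO2}, in terms of maximal truncations; the two formulations agree by Cotlar's inequality. The geometric lemma with exponent $2$ is stable under big pieces as well, see \cite{DS2} and, for metric spaces, \cite[Section 2]{BHHLN}. By Proposition \ref{p:bp2}, it therefore suffices to prove Theorem \ref{sio} for $\Gamma_{\tau}$ with $\tau$ monotone.

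The second tool is the $T1$ theorem in spaces of homogeneous type \cite{DJS,Ch}. Let $\mu$ be comparable to $\calH^{3}$ on a $3$-regular set. Write $K = \sum_{j \in \Z}K_{j}$, where $K_{j} := K \cdot (\chi \circ \delta_{2^{j}})$, and $\chi \in C_{c}^{\infty}(\He \setminus \{0\})$ is even in each variable. Put $\Theta_{j}(p) := \int K_{j}(p^{-1} \cdot q) \, d\mu(q)$. All admissible SIOs are bounded on $L^{2}(\mu)$ if, for each admissible $K$,
\begin{equation}\label{T1} \int_{B(p_{0},r)} \Big|\sum_{j \in \calJ}\Theta_{j}\Big| \, d\mu \lesssim r^{3} \end{equation}
uniformly over all balls and all finite sets $\calJ \subset \{j : 2^{-j} \leq r\}$. Indeed, the terms with $2^{-j} > r$ have a sum of bounded oscillation on $B(p_{0},r)$, and $K(p^{-1})$ is admissible with $K$. So \eqref{T1} gives $T1,T^{\ast}1 \in \mathrm{BMO}$ for the smooth truncations. Weak boundedness follows too, because $\int K_{j}(p^{-1} \cdot q)\varphi(q) \, d\mu(q) = \varphi(p)\Theta_{j}(p) + O(2^{-j}/r)$ for $(1/r)$-Lipschitz $\varphi$.

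\begin{proof}[Proof of Theorem \ref{sio}]
Let $\tau$ be monotone, and let $\mu$ be the image of Lebesgue measure under $\Psi_{\tau}$. By scaling, it suffices to consider points $\Psi_{\tau}(w)$ with $w \in B(0,1)$, and indices $j \geq 0$. For $z = (z_{1},z_{2}) \in \W$, write $w' := w + \delta_{2^{-j}}z$, and let $\Delta_{j}(w,z) := \delta_{2^{j}}(\Psi_{\tau}(w)^{-1} \cdot \Psi_{\tau}(w'))$. In the coordinates $(x,y,t)$,
\[ \Delta_{j}(w,z) = \big(2^{j}[\dot{\tau}(w')-\dot{\tau}(w)], \; z_{1}, \; 4^{j}[\tau(w')-\tau(w)] - 2^{j-1}z_{1}[\dot{\tau}(w)+\dot{\tau}(w')]\big). \]
The functions $k_{j} := 2^{-3j}K_{j} \circ \delta_{2^{-j}}$ are bounded in $C^{2}(\R^{3})$. Since $\Psi_{\tau}$ is bilipschitz, there is a ball $B_{1} = B(0,O(1)) \subset \W$ such that
\[ \Theta_{j}(\Psi_{\tau}(w)) = \int_{B_{1}} k_{j}(\Delta_{j}(w,z)) \, dz. \]
This expression is unchanged for $w \in B(0,1)$ if we subtract $\tau(0)+\dot{\tau}(0)y$ from $\tau$, and multiply by a smooth cut-off equal to $1$ on a large ball. After this, $\mathbf{g} := (\partial_{y}^{2}\tau,\partial_{t}\tau)$ satisfies $\|\mathbf{g}\|_{2} \lesssim 1$.

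\emph{A square function.} This step is a parabolic variant of Dorronsoro's theorem \cite{Do}. Fix $\varphi \in C_{c}^{\infty}(\W)$ with integral $1$, and let $\mathbf{g}_{j} = (a_{j},e_{j}) := \mathbf{g} \ast \varphi_{2^{-j}}$, where $\varphi_{r} := r^{-3}\varphi \circ \delta_{1/r}$. Set
\[ P_{j}(w,z) := (a_{j}(w)z_{1},z_{1},e_{j}(w)z_{2}) \quad \text{and} \quad R_{j} := \Delta_{j}-P_{j}. \]
With $\zeta := \delta_{2^{-j}}\xi$, the Fourier transforms in $w$ of the first and third components of $R_{j}$ are $4^{j}\hat{\tau}(\xi)$ times
\[ i\zeta_{1}(e^{i\zeta \cdot z}-1) + \zeta_{1}^{2}z_{1}\hat{\varphi}(\zeta) \quad \text{and} \quad e^{i\zeta \cdot z}-1-\tfrac{i}{2}\zeta_{1}z_{1}(e^{i\zeta \cdot z}+1) - i\zeta_{2}z_{2}\hat{\varphi}(\zeta). \]
For $z \in B_{1}$, both factors are $O(\min\{\|\zeta\|^{3},\|\zeta\|\})$. Since $\|\xi\|^{2}|\hat{\tau}(\xi)| \sim |\hat{\mathbf{g}}(\xi)|$, we obtain
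\begin{equation}\label{multiplier} |\hat{R}_{j}(\xi,z)| \lesssim \min\{2^{-j}\|\xi\|,2^{j}\|\xi\|^{-1}\}\,|\hat{\mathbf{g}}(\xi)|, \quad \text{hence} \quad \sum_{j}\|R_{j}(\cdot,z)\|_{2}^{2} \lesssim 1. \end{equation}
Testing with the vertical plane of slope $a_{j}(w)$ through $\Psi_{\tau}(w)$ gives $\beta(\Psi_{\tau}(w),2^{-j})^{2} \lesssim \int_{B_{1}}|R_{j}(w,z)|^{2} \, dz$, if $B_{1}$ is large enough. So the geometric lemma follows from \eqref{multiplier}.

\emph{Proof of \eqref{T1}.} Either symmetry of $K$ gives $\int_{B_{1}}k_{j}(P_{j}(w,z)) \, dz = 0$. By Taylor's formula,
\[ \Theta_{j}(\Psi_{\tau}(w)) = \int_{B_{1}} \big[b_{j} \cdot R_{j} + O(|R_{j}|^{2})\big] \, dz, \qquad b_{j} := \nabla k_{j}(P_{j}(w,z)). \]
The quadratic terms are controlled by \eqref{multiplier}. It remains to fix $z \in B_{1}$ and a function $|\psi| \leq \mathbf{1}_{B(0,1)}$, and to bound $\sum_{j \in \calJ}\int \psi\, b_{j} \cdot R_{j} \, dw$. This is a paraproduct estimate.

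Let $\Lambda_{m}$ be convolution with $\theta_{2^{-m}}$, where $\hat{\theta}$ is smooth, real, even, and supported where $\|\xi\| \sim 1$, and $\sum_{m}\Lambda_{m}^{2} = \mathrm{Id}$. Our sum equals
\begin{equation}\label{para} \sum_{l \in \Z}\sum_{j \in \calJ}\int \Lambda_{j+l}(\psi b_{j}) \cdot \Lambda_{j+l}R_{j} \, dw. \end{equation}
By \eqref{multiplier}, $\sum_{j}\|\Lambda_{j+l}R_{j}\|_{2}^{2} \lesssim 4^{-|l|}$. Since $b_{j}(w)$ is a bounded Lipschitz function of $\mathbf{g}_{j}(w)$,
\[ |\Lambda_{m}(\psi b_{j})(w)| \lesssim |\Lambda_{m}\psi(w)| + \int |\theta_{2^{-m}}(v)|\,|\mathbf{g}_{j}(w-v)-\mathbf{g}_{j}(w)| \, dv. \]
By Cauchy--Schwarz and Plancherel, $\sum_{j}\|\Lambda_{j+l}(\psi b_{j})\|_{2}^{2}$ is therefore at most a constant times
\[ \|\psi\|_{2}^{2} + \int \sum_{j}\min\{1,2^{-j-l}\|\xi\|\}^{2}\min\{1,2^{j}\|\xi\|^{-1}\}^{2}\,|\hat{\mathbf{g}}(\xi)|^{2} \, d\xi \lesssim 1+|l|. \]
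So \eqref{para} is $\lesssim \sum_{l}2^{-|l|}(1+|l|)^{1/2} \lesssim 1$.
\end{proof}

\section{A purely unrectifiable graph}\label{s:example}

We construct $\Gamma = \{[\phi(y,u),y,u] : (y,u) \in \W\}$ by adding thin bumps along characteristic curves, as in \cite{NY,CLY1}. The $k^{th}$ layer of bumps changes the spacing of the characteristics by a factor $1 \pm \epsilon_{k}$, where $\sum \epsilon_{k}^{2} = \infty$. A graph $\Gamma_{\tau}$ can only follow this change by making $\partial_{t}\tau$ oscillate, and can only avoid it by leaving $\Gamma$. We will see that both options cost $\epsilon_{k}^{2}$.

\subsection{The construction}
Fix smooth $1$-periodic functions $\kappa \geq 0$ and $\gamma$. We require that $\kappa|_{[0,1]}$ is supported in $(\tfrac{1}{4},\tfrac{3}{4})$ and has integral $1$, and that $\gamma = 1$ on $[0,\tfrac{1}{4}]$ and $\gamma = -1$ on $[\tfrac{1}{2},\tfrac{3}{4}]$. Choose dyadic numbers $\epsilon_{k} \leq \tfrac{1}{2}$ with $\epsilon_{k} \sim k^{-1/2}$. The bumps have dyadic width $a_{k}$, chosen below, and height and amplitude
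\[ b_{k} := \epsilon_{k}^{3}a_{k}^{2} \quad \text{and} \quad \lambda_{k} := \epsilon_{k}^{4}a_{k}. \]
When $k$ is fixed, we omit it from $\epsilon,a,b,\lambda$. Note that $\lambda a = \epsilon b$ and $\lambda = \epsilon^{5/2}\sqrt{b}$. Write $\nabla^{\psi} := \partial_{y} + \psi\,\partial_{u}$.

Let $\phi_{0} := 0$ and $b_{0} := \tfrac{1}{2}$. Suppose that $\phi_{k-1}$ is smooth and bounded, with bounded derivatives of all orders. For each dyadic interval $I$ of length $a$, with left end-point $y_{0}$, define $\sigma$ on $I \times \R$ by
\[ \nabla^{\phi_{k-1}}\sigma = 0 \quad \text{and} \quad \sigma(y_{0},u) = u. \]
There is $C_{k} \geq 1$, independent of $a \leq 1$ and $I$, which bounds the first and second derivatives of $\phi_{k-1}$ and $\sigma$, and such that $|\partial_{u}\sigma-1| \leq C_{k}a$. Choose $a_{k}$ so small that
\begin{equation}\label{scales} C_{k}a_{k} \leq \epsilon_{k}^{2} \quad \text{and} \quad a_{k} \leq b_{k-1}^{4}. \end{equation}
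Then put
\[ \psi_{k}(y,u) := \lambda\,\kappa(y/a)\,\gamma(\sigma(y,u)/b) \quad \text{and} \quad \phi_{k} := \phi_{k-1}+\psi_{k}. \]
Since $\kappa$ vanishes near $\Z$, the function $\phi_{k}$ is again smooth with bounded derivatives. By \eqref{scales}, $\phi_{k}$ converges uniformly to a bounded function $\phi$, and $\|\phi-\phi_{k}\|_{\infty} \lesssim \epsilon_{k}\lambda_{k}$. Moreover,
\begin{align*}
\nabla^{\phi_{k}}\phi_{k}-\nabla^{\phi_{k-1}}\phi_{k-1} &= \nabla^{\phi_{k-1}}\psi_{k} + \psi_{k}\,\partial_{u}\phi_{k-1} + \psi_{k}\,\partial_{u}\psi_{k} \\
&= O(\lambda/a + C_{k}\lambda + \lambda^{2}/b) = O(\epsilon_{k}^{4}).
\end{align*}
So $\nabla^{\phi_{k}}\phi_{k}$ is uniformly bounded and converges uniformly. By \cite[Section 5]{ASV}, if smooth functions $\phi_{k}$ and their intrinsic gradients $\nabla^{\phi_{k}}\phi_{k}$ both converge uniformly, then the graph of the limit is an $\He$-regular surface. This applies to $\Gamma$.

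To see that $\Gamma$ is an iLG, let $p = [x,y,u]$ and $p' = [x',y',u']$ lie on the graph of $\phi_{k}$. Let $c_{1},c_{2}$ be the solutions of $\dot{c}(s) = \phi_{k}(s,c(s))$ through $(y,u)$ and $(y',u')$. Their second derivatives are values of $\nabla^{\phi_{k}}\phi_{k}$, and $v := c_{2}-c_{1}$ does not change sign on $\R$. Hence $|\dot{v}|^{2} \lesssim |v|$, and
\[ |x'-x| \lesssim |\dot{v}(y')| + |y'-y| \lesssim |h(p,p')|^{1/2} + |y'-y|. \]
This estimate passes to the limit.

\subsection{Flatness}
Let $\omega(r) := \sum_{k}\epsilon_{k}^{5/2}\min\{r/\sqrt{b_{k}},\sqrt{b_{k}}/r\}$, so that $\sum_{j \in \Z}\omega(2^{-j}) < \infty$.

\begin{lemma}\label{l:flat}
For all $p = [x,y,u] \in \Gamma$ and $r > 0$, there is $m \in \R$ such that
\[ |\phi(y+z_{1},u+xz_{1}+z_{2})-x-mz_{1}| \lesssim r\,\omega(r), \qquad \|z\| \leq r. \]
\end{lemma}

\begin{proof}
We approximate each $\psi_{k}$ separately. If $\sqrt{b_{k}} < r$, use $|\psi_{k}| \lesssim \epsilon^{5/2}\sqrt{b}$. If $\sqrt{b_{k}} \geq r$, let $l(s) := (y+s,u+xs)$ for $|s| \leq \sqrt{b}$, and let $e(s) := x-\phi_{k-1}(l(s))$. Then $|e(0)| \lesssim \lambda \leq \sqrt{b}$, and
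\[ e' = -\nabla^{\phi_{k-1}}\phi_{k-1} - e\,\partial_{u}\phi_{k-1}. \]
Since $C_{k}\sqrt{b} \leq 1$, Gr\"onwall's lemma gives $|e| \lesssim \sqrt{b}$ and $|e'| \lesssim 1$. Inside each strip $I \times \R$, we have $(\sigma \circ l)' = e\,\partial_{u}\sigma$. Hence $|(\sigma \circ l)'| \lesssim \sqrt{b}$ and $|(\sigma \circ l)''| \lesssim 1$, which gives $|(\psi_{k} \circ l)''| \lesssim \lambda/b$. Also $|\partial_{u}\psi_{k}| \lesssim \lambda/b$. Therefore
\[ \psi_{k}(y+z_{1},u+xz_{1}+z_{2}) = \psi_{k}(y,u) + (\psi_{k} \circ l)'(0)z_{1} + O(\epsilon^{5/2}r^{2}/\sqrt{b}). \]
Now sum over $k$.
\end{proof}

The lemma gives $\beta(p,r) \lesssim \omega(r)$, and hence the geometric lemma. For SIOs, let $\mu$ be the measure on $\Gamma$ whose $\Pi$-image is Lebesgue measure. Then
\[ \Theta_{j}(p) = \int K_{j}([\phi(y+z_{1},u+xz_{1}+z_{2})-x,z_{1},z_{2}]) \, dz. \]
On the other hand, $\int K_{j}([mz_{1},z_{1},z_{2}]) \, dz = \int K_{j}(mz_{1},z_{1},z_{2}) \, dz = 0$. Both integrands vanish unless $\|z\| \lesssim 2^{-j}$. So Lemma \ref{l:flat} gives $|\Theta_{j}| \lesssim \omega(2^{-j})$, and \eqref{T1} holds. This proves the last claim of Theorem \ref{example}.

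\subsection{Unrectifiability}

\begin{proposition}\label{p:null}
If $\tau$ is $L$-monotone, then $\calH^{3}(\Gamma \cap \Gamma_{\tau}) = 0$.
\end{proposition}

\begin{proof}
Implicit constants may depend on $L$. Let
\[ D(y,t) := \dot{\tau}(y,t)-\phi(y,\tau(y,t)), \]
so that $\Gamma \cap \Gamma_{\tau} = \Psi_{\tau}(\{D = 0\})$. Fix a unit dyadic square $Q$. We need to show that $Z := Q \cap \{D = 0\}$ has measure zero.

Let $p,p' \in \Gamma$ have the same projections as $\Psi_{\tau}(w),\Psi_{\tau}(w')$. Then $h(p,p') = h(\Psi_{\tau}(w),\Psi_{\tau}(w')) + D(w)(y'-y)$. Since $\Gamma$ is an iLG and $\Psi_{\tau}$ is Lipschitz,
\begin{equation}\label{Dreg} |D(w')-D(w)| \lesssim d(w,w') + |D(w)(y'-y)|^{1/2}. \end{equation}

Fix a power of two $M \sim L$ with $M \geq 3L$. For large $k$, partition $Q$ into products $P = I \times J$ of dyadic intervals with $|I| = a_{k}$ and $|J| = Mb_{k}$. These partitions are nested; let $\E_{k}$ be the associated conditional expectations. By \eqref{scales}, the sets
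\[ W_{k} := \{w \in Q : \lambda_{k}/100 \leq |D(w)| \leq \sqrt{a_{k}}\} \]
are pairwise disjoint for large $k$. We claim that if $k$ is large and $P$ meets $Z$, then
\begin{equation}\label{dichotomy} |P \cap W_{k}| + \int_{P}|\E_{k+1}\partial_{t}\tau-\E_{k}\partial_{t}\tau|^{2} \gtrsim \epsilon_{k}^{2}|P|. \end{equation}
Summing over $P$ and $k$ then gives $|Z|\sum \epsilon_{k}^{2} \lesssim 1+\|\partial_{t}\tau\|_{L^{2}(Q)}^{2} < \infty$, and hence $|Z| = 0$.

To prove \eqref{dichotomy}, note first that $|D| \lesssim a$ on $P$ by \eqref{Dreg}. So $|D| \leq \sqrt{a}$ on $P$. Call $t \in J$ \emph{fast} if $\int_{I}|D(y,t)| \, dy > \lambda a/50$. For fast $t$, the set
\[ \{y \in I : |D(y,t)| \geq \lambda/100\} \]
has length $\gtrsim \epsilon^{2}a$. If $|D(\cdot,t)| \leq \epsilon^{2}a$ on $I$, this follows from the definition of "fast". Otherwise, \eqref{Dreg} shows that $|D(\cdot,t)| \geq \epsilon^{2}a/2$ on a subinterval of length $\gtrsim \epsilon^{2}a$.

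Let $y_{0}$ be the left end-point of $I$. Let $J_{+}$ and $J_{-}$ be the sets of $t \in J$ for which $\tau(y_{0},t)/b$ lies in $\Z+[\tfrac{1}{16},\tfrac{3}{16}]$ and $\Z+[\tfrac{9}{16},\tfrac{11}{16}]$, respectively. By the choice of $M$, both have measure $\gtrsim |J|$. If one of them consists of fast points, then $|P \cap W_{k}| \gtrsim \epsilon^{2}|P|$, and \eqref{dichotomy} holds.

Otherwise, pick $t_{\pm} \in J_{\pm}$ which are not fast, and let $s_{\pm}(y) := \sigma(y,\tau(y,t_{\pm}))$. Since $\nabla^{\phi_{k-1}}\sigma = 0$,
\[ \dot{s}_{\pm} = \partial_{u}\sigma \cdot (\dot{\tau}-\phi_{k-1}) = (1+O(\epsilon^{2}))\,(D+\psi_{k}+O(\epsilon\lambda)). \]
The total variation of $s_{\pm}$ on $I$ is therefore $O(\lambda a) = O(\epsilon b)$, which is below $b/16$ for large $k$. So $\gamma(s_{\pm}/b) = \pm 1$ on $I$, and $\psi_{k} = \pm\lambda\kappa(y/a)$ along the two curves. Let $I'$ and $I''$ be the first and last quarters of $I$. Integrating, we find
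\[ |s_{\pm}(y'')-s_{\pm}(y') \mp \epsilon b| \leq \epsilon b/10, \qquad y' \in I', \; y'' \in I''. \]
The function $v := \tau(\cdot,t_{+})-\tau(\cdot,t_{-})$ satisfies $|v| \lesssim b$, so $v = s_{+}-s_{-}+O(\epsilon^{2}b)$ on $I$. Hence $v(y'')-v(y') \geq \epsilon b$. If $J'$ is the interval between $t_{-}$ and $t_{+}$, it follows that
\[ \Big|\int_{I'' \times J'}\partial_{t}\tau-\int_{I' \times J'}\partial_{t}\tau\Big| \geq \frac{\epsilon ab}{4}. \]
Replacing $\partial_{t}\tau$ by $\E_{k+1}\partial_{t}\tau$ changes the left hand side by $O(ab_{k+1}) = O(\epsilon^{2}ab)$. Replacing it by $\E_{k}\partial_{t}\tau$ makes the left hand side vanish. Thus $\int_{P}|\E_{k+1}\partial_{t}\tau-\E_{k}\partial_{t}\tau| \gtrsim \epsilon|P|$, and \eqref{dichotomy} follows from Cauchy--Schwarz.
\end{proof}

\begin{proof}[Proof of Theorem \ref{example}]
Suppose that $\calH^{3}(\Gamma \cap f(E)) > 0$ for some Lipschitz map $f \colon E \to \He$. After restricting $f$, we may assume that $E$ is bounded and $f(E) \subset \Gamma$. By \eqref{area}, $|\Pi(f(E))| > 0$. Corollary \ref{c:piece} gives a monotone $\tau$ with $\calH^{3}(f(E) \cap \Gamma_{\tau}) > 0$. This contradicts Proposition \ref{p:null}.
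\end{proof}

\end{document}
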